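\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title[The $H^{2|4}$ phase transition in high dimensions]{Monotonicity, uniqueness of the phase transition and mean-field exponents for the $H^{2|4}$ model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the order parameter of the $H^{2|4}$ supersymmetric hyperbolic sigma model on $\Z^d$, or equivalently of the arboreal gas, increases with the inverse temperature. This holds for nearest-neighbour weights when $d$ is large and for sufficiently spread-out weights in every dimension $d>6$. The model therefore has exactly one phase transition. We show that it is sharp and continuous, with mean-field critical exponents, and we obtain a two-sided infrared bound at all temperatures. The proof represents the model by a repulsive walk whose lace expansion also converges in the ordered phase.
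\end{abstract}

\maketitle

\section{Introduction}
Poudevigne's monotonicity theorem~\cite{Pou} for the $H^{2|2}$ model shows that the associated reinforced walks on $\Z^d$ pass only once from recurrence to transience. Huang and Zeng~\cite{HZ} found a supersymmetric proof and a multivariate extension. Part of their motivation was the $H^{2|4}$ model, for which monotonicity is conjectured~\cite[Section~5]{BH} and uniqueness of the transition is open. We prove monotonicity of the order parameter and uniqueness of the transition for the translation-invariant $H^{2|4}$ model in high dimensions, and we determine its critical behaviour; see Theorem~\ref{th:main}.

We first describe the model without Grassmann variables. Let $V$ be a finite set and $\delta$ an additional root vertex. Assign weights $W_{xy}=W_{yx}\ge0$ to pairs of distinct vertices, and write $h_x=W_{x\delta}$. The \emph{arboreal gas} is the measure $\PP$ on spanning forests $F$ of $V\cup\{\delta\}$ proportional to $W^F=\prod_{e\in F}W_e$. By~\cite{CJSSS,BCHS}, we have $\PP[x\lr\delta]=\int e^{t_x}d\nu_\delta(t)$, where
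\[
 d\nu_\delta(t)\propto e^{-\frac12\sum_{x,y}W_{xy}(\cosh(t_x-t_y)-1)}\Big(\mathcal D_W(t)\,e^{-2\sum_xt_x}\Big)^{3/2}\prod_{x\in V}dt_x,\qquad t_\delta=0,
\]
is the $t$-field of the $H^{2|4}$ model, and $\mathcal D_W(t)$ is the sum over spanning trees of $\prod W_{xy}e^{t_x+t_y}$. The exponent $1/2$ in place of $3/2$ gives the $H^{2|2}$ model. We only use the forest description.

Let $D$ be an even probability distribution on $\Z^d$, with $D(0)=0$, whose support is finite and generates $\Z^d$. On the torus $\T=(\Z/L\Z)^d$, let $\PP^L_{\beta,h}$ be the arboreal gas with $W_{xy}=\beta D(y-x)$ and $h_x=h$. For $h>0$ put
\[
 M(\beta,h)=\lim_{L\to\infty}\PP^L_{\beta,h}[0\lr\delta],\qquad
 \tau_{\beta,h}(x)=\lim_{L\to\infty}\PP^L_{\beta,h}[0\lr x,\ 0\nlr\delta],
\]
and
\[
 \theta(\beta)=\lim_{h\downarrow0}M(\beta,h),\qquad \tau_\beta(x)=\lim_{h\downarrow0}\tau_{\beta,h}(x),\qquad\chi(\beta)=\sum_x\tau_\beta(x).
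\]
These limits exist by Appendix~\ref{app:limit}. The order parameter $\theta$ is the percolation probability of~\cite{BCH}. It is also the limiting probability, at $h=0$, that the origin is connected to the boundary of a large wired box. The closest earlier result describes the two ends of the phase diagram.

\begin{theoA}[Bauerschmidt, Crawford and Helmuth~\cite{BCH}]\label{th:BCH}
Consider the nearest-neighbour model in dimension $d\ge3$. If $\beta$ is small, then $\theta(\beta)=0$. If $\beta$ is large, then $\theta(\beta)=1-O(1/\beta)$ and $\tau_\beta(x)\sim c(\beta)|x|^{2-d}$ with $c(\beta)>0$.
\end{theoA}

The usual route through the intermediate range of $\beta$ is a correlation inequality. Here, monotonicity of $\PP[x\lr\delta]$ in every edge weight is the weighted form of the negative correlation conjecture for forests~\cite{Kahn,GW}. That conjecture is known up to a constant factor~\cite{BrH} and on special graphs; see~\cite{CR,TZ} for recent work. The transition is understood on the complete graph~\cite{LP,MY} and on wired trees~\cite{Easo,RX}. On $\Z^d$, simulations and field theory predict mean-field behaviour above dimension six~\cite{DGS,Kle}.

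Our only hypothesis is that the number
\[
 \eps=\eps(D)=\bigg(\int_{[-\pi,\pi]^d}\frac{|\hat D(k)|^3}{(1-\hat D(k))^3}\frac{dk}{(2\pi)^d}\bigg)^{1/3},\qquad \hat D(k)=\sum_xD(x)e^{ik\cdot x},
\]
is small. It tends to zero for the nearest-neighbour distribution as $d\to\infty$. For each $d>6$, it tends to zero as $R\to\infty$ for the uniform distribution on $\{0<|x|_\infty\le R\}$.\footnote{In the first case, $\eps^6\le\int\hat D^2\int(1-\hat D)^{-6}$. Here $\int\hat D^2=1/2d$, and for $d\ge13$ Jensen's inequality bounds the last integral by its value at $d=13$. In the second case, $\int\hat D^2=O(R^{-d})$ and the standard bound $1-\hat D(k)\ge c_d\min(1,R^2|k|^2)$ give $\eps^3=O(R^{-d})$.} Throughout, $C$ denotes an absolute constant and $O(\eps)$ a quantity bounded by $C\eps$, uniformly in all parameters.

\begin{theo}[Monotonicity and phase diagram of the $H^{2|4}$ model]\label{th:main}
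There is an absolute constant $\eps_0>0$ such that the following holds whenever $\eps(D)\le\eps_0$.
\begin{enumerate}
\item[(i)] For every $h>0$, the function $\beta\mapsto M(\beta,h)$ is strictly increasing on $[0,\infty)$.
\item[(ii)] The function $\theta$ is continuous and non-decreasing. There is $\beta_c=1+O(\eps)$ such that, for all $\beta\ge0$,
\[
 \frac1{\chi(\beta)}=(1+O(\eps))(\beta_c-\beta)_+,\qquad\frac{\theta(\beta)}{1-\theta(\beta)}=(1+O(\eps))(\beta-\beta_c)_+ .
\]
\item[(iii)] For all $\beta\ge0$ and $h>0$, the number $M=M(\beta,h)$ satisfies the equation of state
\[
 \frac hM=(1+O(\eps))\frac M{1-M}-(1+O(\eps))(\beta-\beta_c).
\]
In particular, $M(\beta_c,h)=(1+O(\eps))\sqrt h$ for small $h$.
\item[(iv)] For all $\beta\ge0$, $h>0$ and $k\in[-\pi,\pi]^d$,
\[
 \hat\tau_{\beta,h}(k)=\frac{1+O(\eps)}{h/M+\beta(1-\hat D(k))}.
\]
The same holds almost everywhere for $\hat\tau_\beta$, with $1/\chi(\beta)$ in place of $h/M$.
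\end{enumerate}
\end{theo}

Thus $\theta(\beta)>0$ if and only if $\beta>\beta_c$, and $\chi(\beta)<\infty$ if and only if $\beta<\beta_c$. Below $\beta_c$, connection probabilities decay exponentially (Corollary~\ref{cor:torus}). The exponents of the order parameter, the susceptibility and the critical isotherm take their mean-field values $1$, $1$ and $2$, and the anomalous dimension vanishes in Fourier space. Part (iv) also shows that the massless behaviour found in Theorem~\ref{th:BCH} for large $\beta$ holds, in Fourier space, for every $\beta\ge\beta_c$.

We do not prove the negative correlation conjecture on general graphs, and the theorem does not cover $3\le d\le6$.

\subsection{Overview of the method}
The two-point function of the arboreal gas is a sum over self-avoiding paths. We show that on every weighted graph this walk is repulsive, and that the repulsion between two of its points is bounded by the longitudinal correlation function. That function is in turn bounded by $\tau$ as a quadratic form. These facts come from a recursion in the spirit of Heilmann--Lieb~\cite{HL} and Scott--Sokal~\cite{SS}, applied to the fermionic formula of~\cite{CJSSS}. A similar many-body repulsion appears in Helmuth's study of loop-weighted walk~\cite{Hel}.

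We then apply the lace expansion of Brydges and Spencer~\cite{BS}, with a bootstrap modelled on~\cite[Chapter~5]{Sl}. The continuity argument runs in the field, from $h=\infty$ downwards, so it needs no monotonicity in $\beta$. The activity of the walk is $\beta(1-M)$ rather than $\beta$, and a Ward identity keeps the walk subcritical for every $h>0$. This is why the expansion reaches the ordered phase.

The main difficulty is to differentiate in $\beta$, because the interaction itself depends on $\beta$ in a non-monotone way. Lemma~\ref{lem:response} shows that this dependence is, up to a small error, only through the single number $M$. The result is the approximate Burgers equation
\begin{equation}\label{eq:burgers}
 \partial_\beta M=(1+O(\eps))\,M\,\partial_hM
\end{equation}
on large tori. It plays the part of the differential inequalities of Aizenman--Newman~\cite{AN} and Barsky--Aizenman~\cite{BA} in the theory of high-dimensional percolation~\cite{HS}.

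\section{Proof of the $H^{2|4}$ monotonicity theorem}

\subsection{Conventions and forest identities}
In this subsection and the next, the finite set $V$ and the weights $W_{xy},h_x\ge0$ are arbitrary. Summing over the edges at $\delta$, the partition function is
\[
 Z=\sum_FW^F\prod_{T}\Big(1+\sum_{x\in T}h_x\Big),
\]
where $F$ runs over the spanning forests of $V$ and $T$ over the trees of $F$. It is affine in each $h_x$. For $S\subset V$, put $Z_S=(\prod_{x\in S}\partial_{h_x})Z\ge1$. This is the total weight of the forests of $V\cup\{\delta\}$ in which the points of $S\cup\{\delta\}$ lie in distinct trees. Define
\[
 \rho^S(A)=\one_{A\cap S=\emptyset}\frac{Z_{S\cup A}}{Z_S},\qquad\rho=\rho^\emptyset .
\]
We write $x$ for $\{x\}$. For disjoint $A,A'$ we have the chain rule $\rho^S(A\cup A')=\rho^S(A)\rho^{S\cup A}(A')$. Put
\[
 \tau(x,y)=\PP[x\lr y,\ x\nlr\delta],\qquad u(x,y)=1-\frac{\rho^y(x)}{\rho(x)},
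\]
so that $u(x,x)=1$. A walk $\gamma=(\gamma_0,\dots,\gamma_m)$ in $V$ has weight $W^\gamma=\prod_iW_{\gamma_{i-1}\gamma_i}$. We also write $\gamma$ for its vertex set, and $\gamma[s,t)$ for $\{\gamma_i:s\le i<t\}$, with the same notation for other intervals. A \emph{path} is a self-avoiding walk with $m\ge0$ steps.

\begin{lemm}\label{lem:forest}
For $x,y\in V$,
\begin{gather}
 \tau(x,y)=\sum_{\text{paths }\gamma:x\to y}W^\gamma\rho(\gamma),\label{eq:path}\\
 1-\rho(x)=\PP[x\lr\delta]=\sum_y\tau(x,y)h_y,\label{eq:ward}\\
 -\partial_{h_x}\partial_{h_y}\log Z=\rho(x)\rho(y)u(x,y)=\tau(x,y)-\operatorname{Cov}(\one_{x\nlr\delta},\one_{y\nlr\delta}).\label{eq:hess}
\end{gather}
\end{lemm}

\begin{proof}
Consider the forests that contain $\gamma$ and do not connect it to $\delta$. Deleting the edges of $\gamma$ maps them bijectively onto the forests that separate the points of $\gamma\cup\{\delta\}$. This gives~\eqref{eq:path}. Identity~\eqref{eq:ward}, the Ward identity used in~\cite{BCH}, follows by deleting the last edge on the way from $x$ to $\delta$. For $x\neq y$, the left side of~\eqref{eq:hess} is $\rho(x)\rho(y)-\rho(\{x,y\})$, while $\PP[x\nlr\delta,\,y\nlr\delta]=\rho(\{x,y\})+\tau(x,y)$. For $x=y$, all three expressions equal $\rho(x)^2$.
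\end{proof}

A \emph{loop} at $x$ is a path $\ell=(\ell_0,\dots,\ell_m)$ with $\ell_0=x$ and $m\ge1$, closed by a step from $\ell_m$ to $\ell_0$. Its weight is $w=w_1+w_2$, where
\[
 w_1(\ell)=\one_{m=1}W_{\ell_0\ell_1},\qquad w_2(\ell)=W_{\ell_0\ell_1}\cdots W_{\ell_{m-1}\ell_m}W_{\ell_m\ell_0}.
\]
Put $a_x=1+h_x+\sum_{y\in V\setminus x}W_{xy}$.

\begin{lemm}[Loop recursion]\label{lem:rec}
For $x\notin S$,
\begin{equation}\label{eq:rec}
 \frac1{\rho^S(x)}=a_x-\sum_{\ell\text{ at }x}w(\ell)\prod_{j=1}^m\rho^{S\cup\ell[0,j)}(\ell_j).
\end{equation}
\end{lemm}

\begin{proof}
A tree has one more vertex than edges, so $1+\sum_{x\in T}h_x=\sum_{x\in T}(1+h_x)-|E(T)|$. Hence $Z$ counts forests in which each tree carries either a marked vertex, of weight $1+h_x$, or a marked edge, of weight $-1$. The marked edges form a matching $\mathsf m$. Removing them leaves a forest in which each tree is rooted at a vertex of $\mathsf m$ or at a marked vertex. By the matrix-tree theorem,
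\[
 Z=\sum_{\mathsf m}(-1)^{|\mathsf m|}W^{\mathsf m}\det\big(\operatorname{diag}(a)-W\big)\big|_{V\setminus V(\mathsf m)} .
\]
Expand each determinant into cycles. The field enters only through $a$, so
\begin{equation}\label{eq:cycles}
 Z_S=\sum_{\mathcal F}\ \prod_{\ell\in\mathcal F}(-w(\ell))\prod_{y\notin S\cup V(\mathcal F)}a_y ,
\end{equation}
where $\mathcal F$ runs over families of disjoint loops in $V\setminus S$, taken up to cyclic rotation. Sorting by the loop that covers $x$, if there is one, gives $Z_S=a_xZ_{S\cup x}-\sum_\ell w(\ell)Z_{S\cup\ell}$, the sum being over loops at $x$ that avoid $S$. Divide by $Z_{S\cup x}$ and use the chain rule.
\end{proof}

\begin{rema}[The mean-field equation]
The following approximation is only a guide. On the torus, drop $w_2$ from~\eqref{eq:rec} and replace each $\rho^S(y)$ by $1-M$. The result is
\[
 \frac hM=\frac M{1-M}-(\beta-1),
\]
whose solution satisfies $\partial_\beta M=M\partial_hM$. The work below controls the error in this approximation, together with its first derivatives.
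\end{rema}

\subsection{Repulsion inequalities}
Let $\partial$ be a derivative with respect to the weights, and put $q^S(x)=-\partial\log\rho^S(x)$ for $x\notin S$.

A \emph{link} is a pair $\lambda=(\ell,j)$ of a loop and an index $1\le j\le m$. It starts at $\lambda^-=\ell_0$, ends at $\lambda^+=\ell_j$, and has \emph{trace} $[\lambda]=\ell[0,j)$. Its weight is $K^S(\lambda)=w(\ell)\rho^S(\ell)$. We write $v\in\lambda$ for $v\in\ell$, and $|\lambda|=m+1$. Differentiating~\eqref{eq:rec} gives
\begin{equation}\label{eq:lin}
 q^S(x)=\sigma^S(x)+\sum_{\lambda^-=x}K^S(\lambda)\,q^{S\cup[\lambda]}(\lambda^+),\qquad
 \sigma^S(x)=\rho^S(x)\,\partial a_x-\sum_{\ell\text{ at }x}\rho^S(\ell)\,\partial w(\ell).
\end{equation}
Terms with a zero coefficient are omitted, here and below.

A \emph{chain} $\omega=(\lambda_1,\dots,\lambda_n)$ from $x$ is a sequence of $n\ge0$ links, the first starting at $x$ and each subsequent one starting where the previous one ends. Let $\omega^+$ be its endpoint, and put
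\[
 [\omega]=\bigcup_i[\lambda_i],\qquad K^S(\omega)=\prod_iK^{S\cup[\lambda_1]\cup\dots\cup[\lambda_{i-1}]}(\lambda_i),\qquad K=K^\emptyset.
\]
A chain of positive weight has at most $|V|$ links, so the iteration of~\eqref{eq:lin} terminates. For $\partial=\partial_{h_y}$ it gives
\begin{equation}\label{eq:chain}
 q^S_y(x):=-\partial_{h_y}\log\rho^S(x)=\sum_{\omega:x\to y}K^S(\omega)\,\rho^{S\cup[\omega]}(y).
\end{equation}
By~\eqref{eq:hess}, $q_y^\emptyset(x)=\rho(y)u(x,y)$.

\begin{prop}\label{prop:rep}
The following hold on every finite weighted graph.
\begin{enumerate}
\item[(a)] $\rho^S(A)$ is non-increasing in $S$ and in each $h_y$. Moreover $0\le q^S_y(x)\le q^\emptyset_y(x)$.
\item[(b)] For all $S,S',A\subset V$,
\[
 0\le\rho^{S'}(A)-\rho^{S\cup S'}(A)\le\rho^{S'}(A)\sum_{x\in A}\sum_{y\in S}u(x,y).
\]
\item[(c)] As quadratic forms, $0\le\big(\rho(x)\rho(y)u(x,y)\big)_{x,y}\le\big(\tau(x,y)\big)_{x,y}$.
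\end{enumerate}
\end{prop}

\begin{proof}
(a) The sum~\eqref{eq:chain} is non-negative, so $\rho^S(x)$ is non-increasing in $h_y$. For $y\notin S\cup x$, its limit as $h_y\to\infty$ is $\rho^{S\cup y}(x)$. This gives monotonicity in $S$, and the chain rule extends both statements to sets $A$. Each term of~\eqref{eq:chain} is therefore non-increasing in $S$.

(b) For $x\notin S$ and $y\notin S\cup x$, integrate $q^S_y(x)\le q_y^\emptyset(x)$ in $h_y$ up to infinity. This gives $\rho^{S\cup y}(x)\ge(1-u(x,y))\rho^S(x)$, which is trivial in the remaining cases. Apply it to each pair $(x,y)\in A\times S$ using the chain rule. Since $0\le u\le1$, we have $\prod(1-u)\ge1-\sum u$.

(c) The upper bound follows from~\eqref{eq:hess}. The lower bound says that $\log Z$ is concave in $(h_x)$. This is a special case of~\cite{BrH}, and it has the following short proof. We show by downward induction on $S$ that $\rho^S(x)$ is log-convex. By induction, each product in~\eqref{eq:rec} is log-convex or zero, hence convex. So $1/\rho^S(x)$ is concave and positive, hence log-concave. Finally, $Z_V=1$, so $-\log Z=\log\rho(V)$ is convex by the chain rule.
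\end{proof}

\subsection{The infrared bound}\label{sec:ir}
We now work on $\T$. Fix $\beta_0,h_0>0$, let $0<\beta\le\beta_0$ and $h\ge h_0$, and take $L$ large depending on $D,\beta_0,h_0$. We assume that $\eps$ is below a small absolute constant. The functions $\tau(x)=\tau(0,x)$ and $u(x)=u(0,x)$ are even. Write $\one_0$ for the indicator of the origin, and set
\[
 r=\rho(0),\quad M_L=1-r,\quad z=\beta r,\quad G=\tau/r,\quad H=zD*G,\quad\bar H=\one_0+H.
\]
We have $G(0)=1$. Identities~\eqref{eq:rec} and~\eqref{eq:ward} give
\begin{equation}\label{eq:apriori}
 \frac1{1+\beta+h}\le r\le\frac1{1+h},\qquad\mu:=\frac1{\hat G(0)}=\frac{hr}{1-r}\in\Big[\frac h{h+\beta},1\Big].
\end{equation}
Proposition~\ref{prop:rep}(c) gives
\begin{equation}\label{eq:uG}
 0\le r\hat u(k)\le\hat G(k).
\end{equation}

\subsubsection{Norms and arcs}
Let $\|f\|_p$ be the $\ell^p(\T)$ norm of $f$. Let $|f|_p$ be the $L^p$ norm of $\hat f$ for the uniform probability measure on the dual torus, so that $|f|_p$ is non-decreasing in $p$. We use H\"older's inequality and the Hausdorff--Young inequality in the forms
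\begin{equation}\label{eq:norms}
 |f*g|_p\le\|f\|_1|g|_p,\quad|f*g|_{3/2}\le|f|_3|g|_3,\quad\|f*g\|_\infty\le|f|_{3/2}|g|_3,\quad\|f\|_3\le|f|_{3/2}.
\end{equation}

An \emph{arc} from $x$ to $y$ is a walk $\gamma=(x,\gamma_1,\dots,\gamma_m)$ with $m\ge1$, $\gamma_m=y$, and $\gamma_1,\dots,\gamma_m$ distinct. We give it the weight $W^\gamma\rho(\gamma(0,m])$, so the initial vertex is not counted. By~\eqref{eq:path}, the total weight of such arcs is $H(y-x)$. It becomes $\bar H(y-x)$ if the empty arc is allowed. By Proposition~\ref{prop:rep}(a), $\rho(A\cup A')\le\rho(A)\rho(A')$ for disjoint sets. We may therefore bound a sum over paths or loops by cutting them at marked vertices and summing each arc separately.

Our reference propagator is $\hat g(k)=(1-(1-\mu)\hat D(k))^{-1}$. It satisfies
\begin{equation}\label{eq:g}
 \hat g\ge\tfrac12,\qquad(1-\hat D)\hat g\le2,\qquad|D*g|_3\le3\eps,\qquad|g|_3\le1+3\eps .
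\end{equation}
For the third bound, put $\mu_0=h_0/(h_0+\beta_0)$. Then
\[
 |\hat D|\hat g\le\frac{|\hat D|}{1-(1-\mu_0)\hat D_+}\le\frac{2|\hat D|}{1-\hat D}.
\]
The middle function is continuous, so its Riemann sums converge as $L\to\infty$. The fourth bound follows from $\hat g=1+(1-\mu)\hat D\hat g$.

Write $f_k(x)=(1-\cos k\cdot x)f(x)$. The bootstrap hypothesis is
\begin{equation}\label{eq:boot}
 z\le2,\qquad\hat G\le2\hat g,\qquad|G_k|_{3/2}\le20(1-\hat D(k))\quad\text{for all }k.
\end{equation}

\begin{lemm}\label{lem:lines}
Assume~\eqref{eq:boot}. Then
\[
 |G|_3+|\bar H|_3\le C,\qquad|D|_3+|D*G|_3\le C\eps,\qquad|H|_3\le Cz\eps .
\]
Moreover, there are even functions $H'_k\ge H_k$ and $\bar u\ge u$ with
\[
 |H'_k|_{3/2}\le C(1-\hat D(k)),\qquad|\bar u-\one_0|_3\le C\eps .
\]
\end{lemm}

\begin{proof}
The first bounds follow from~\eqref{eq:g} and $\hat G\ge0$. We will use the elementary inequality
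\begin{equation}\label{eq:cos}
 1-\cos(t_1+\dots+t_n)\le n\sum_i(1-\cos t_i).
\end{equation}
It allows us to take $H'_k=2z(D_k*G+D*G_k)$, and $\|D_k\|_1=1-\hat D(k)$.

Split $K(\lambda)=K_1(\lambda)+K_2(\lambda)$ according to $w=w_1+w_2$. Using $\rho(\{0,x\})\le r^2$ for the first part, and cutting the loop into two arcs for the second, we get
\begin{equation}\label{eq:K12}
 \sum_{\lambda:0\to x}K_1(\lambda)\le zrD(x),\qquad\sum_{\lambda:0\to x}K_2(\lambda)\le H(x)^2 .
\end{equation}
Equation~\eqref{eq:lin} for $\partial_{h_y}$, together with $q^S_y\le q_y^\emptyset$, now gives $u\le\one_0+zrD*u+H^2*u$. Since $\|H^2\|_1=|H|_2^2\le C\eps^2$, we may iterate this to obtain
\[
 u\le\bar u:=\sum_{j\ge0}(H^2)^{*j}*(\one_0+zrD*u).
\]
By~\eqref{eq:uG}, $|rD*u|_3\le|D*G|_3\le C\eps$, which proves the last bound.
\end{proof}

\subsubsection{The lace expansion}
For a walk $\gamma$ and $s<t$, define $U_{st}$ by
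\[
 \rho^{\gamma[s,t)}(\gamma_t)=(1-U_{st})\,\rho^{\gamma(s,t)}(\gamma_t),
\]
with $U_{st}=0$ if $\gamma_t\in\gamma(s,t)$. This number depends only on $\gamma_s,\dots,\gamma_t$, and it is invariant under translations and under $x\mapsto-x$. By Proposition~\ref{prop:rep}(b),
\begin{equation}\label{eq:U}
 0\le U_{st}\le u(\gamma_t-\gamma_s)\le1.
\end{equation}
Put $\Phi[i,j]=\prod_{i\le s<t\le j}(1-U_{st})$. By telescoping, $\Phi[0,m]=\rho(\gamma)/r^{m+1}$ if $\gamma$ is a path, and $\Phi[0,m]=0$ otherwise. So~\eqref{eq:path} becomes
\[
 G(x)=\sum_{\text{walks }\gamma:0\to x}z^mD^\gamma\,\Phi[0,m],\qquad D^\gamma=\prod_iD(\gamma_i-\gamma_{i-1}).
\]

We recall the algebraic identity of~\cite{BS}; see~\cite[Sections~3.2--3.3]{Sl}. A \emph{lace} on $[0,j]$ with $N$ edges is a set $\mathcal L=\{s_1t_1,\dots,s_Nt_N\}$. It equals $\{0j\}$ when $N=1$, and for $N\ge2$ it satisfies
\[
 0=s_1<s_2<t_1\le s_3<t_2\le\dots\le s_N<t_{N-1}<t_N=j .
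\]
For arbitrary numbers $U_{st}$ and $m\ge1$,
\begin{gather*}
 \Phi[0,m]=\Phi[1,m]+\sum_{j=1}^m\sum_{N\ge1}(-1)^NJ^{(N)}[0,j]\,\Phi[j,m],\\
 J^{(N)}[0,j]=\sum_{\mathcal L}\prod_{st\in\mathcal L}U_{st}\prod_{st\in\mathcal C(\mathcal L)}(1-U_{st}).
\end{gather*}
Here $\mathcal L$ runs over the laces on $[0,j]$ with $N$ edges, and $\mathcal C(\mathcal L)$ is the set of edges compatible with $\mathcal L$. We only need to know that $\mathcal C(\mathcal L)$ contains every pair with $p<s<t\le p'$, where $p,p'$ are consecutive endpoints of edges of $\mathcal L$.

Put $\Pi^{(N)}(x)=\sum_{\gamma:0\to x}z^mD^\gamma J^{(N)}[0,m]$, the sum being over walks with $m\ge1$ steps, and let $\Pi=\sum_N(-1)^N\Pi^{(N)}$. In Appendix~\ref{app:diagrams} we deduce from Lemma~\ref{lem:lines} that, under~\eqref{eq:boot},
\begin{equation}\label{eq:Pi}
 \sum_N\sum_x\Pi^{(N)}(x)\le C\eps,\qquad\sum_N\sum_x(1-\cos k\cdot x)\Pi^{(N)}(x)\le C\eps(1-\hat D(k)).
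\end{equation}
Summing the algebraic identity over walks then gives $G=\one_0+(zD+\Pi)*G$, with $\Pi$ even.

\begin{prop}[Infrared bound]\label{prop:ir}
The bounds~\eqref{eq:boot} hold. Moreover,
\begin{equation}\label{eq:ir}
 z+\mu=1+O(\eps),\qquad\hat\tau(k)=\frac{1+O(\eps)}{h/M_L+\beta(1-\hat D(k))}.
\end{equation}
\end{prop}

\begin{proof}
Assume first that~\eqref{eq:boot} holds. Then $1/\hat G=1-z\hat D-\hat\Pi$. At $k=0$ this gives $z+\mu=1+O(\eps)$. By~\eqref{eq:Pi} and the second bound in~\eqref{eq:g},
\[
 \frac1{\hat G}=\mu+(z+O(\eps))(1-\hat D)=\frac{1+O(\eps)}{\hat g}=(1+O(\eps))\big(\mu+z(1-\hat D)\big).
\]
Dividing by $r$ proves~\eqref{eq:ir}. It also improves the first two constants in~\eqref{eq:boot} to $1+C\eps$.

For the third constant, put $f=zD+\Pi$ and $\alpha(k)=\|f_k\|_1\le(1+C\eps)(1-\hat D(k))$. We have $1/\hat G(l\pm k)=1/\hat G(l)+I_1\pm I_2$, where
\[
 I_1=\sum_xf_k(x)\cos l\cdot x,\qquad I_2=\sum_xf(x)\sin k\cdot x\,\sin l\cdot x .
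\]
Here $|I_1|\le\alpha(k)$, and $I_2^2\le4\alpha(k)\alpha(l)$ by the Cauchy--Schwarz inequality. With $\hat G_\pm=\hat G(l\pm k)$, a direct computation gives
\[
 \widehat{G_k}(l)=\hat G(l)-\tfrac12(\hat G_++\hat G_-)=\tfrac12I_1\hat G(l)(\hat G_++\hat G_-)-I_2^2\,\hat G(l)\hat G_+\hat G_- .
\]
Since $\alpha(l)\hat G(l)\le2+C\eps$ and $|G|_3\le1+C\eps$, we obtain $|G_k|_{3/2}\le(9+C\eps)(1-\hat D(k))$.

Thus~\eqref{eq:boot} implies the same inequalities with strictly smaller constants. The three quantities $z$, $\max_k\hat G/\hat g$ and $\max_{k\ne0}|G_k|_{3/2}/(1-\hat D(k))$ are continuous in $h$. By~\eqref{eq:apriori}, $r\to0$ and $\mu\to1$ as $h\to\infty$. Hence $G\to\one_0$, and the three quantities tend to $0,1,0$. So~\eqref{eq:boot} holds for large $h$, and by continuity for all $h\ge h_0$.
\end{proof}

\subsection{A response lemma}
We keep the setting of Section~\ref{sec:ir}, where Lemma~\ref{lem:lines} is now unconditional. Let $\partial$ be either $\partial_h$ or $\beta\partial_\beta$, and put
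\[
 q=q^\emptyset(0)=-\partial\log r,\qquad b=r\,\partial(\beta+h)>0 .
\]
Thus $b=r$ in the first case and $b=z$ in the second. The next lemma compares the response $q^S(x)$ with the translation-invariant response $q$, without assuming a sign for either.

\begin{lemm}[Response lemma]\label{lem:response}
There is $\varphi:\T\to[0,\infty)$ with $|\varphi|_{3/2}\le C(b+|q|)$ such that
\begin{equation}\label{eq:resp}
 |q^S(x)-q|\le\sum_{y\in S}\varphi(y-x)\qquad\text{for all }S\subset\T\text{ and }x\notin S.
\end{equation}
\end{lemm}

\begin{proof}
Since $\T$ is finite, a large constant function satisfies~\eqref{eq:resp}. We show that from any $\varphi\ge0$ satisfying~\eqref{eq:resp}, one obtains another such function $\varphi'$ with
\begin{equation}\label{eq:contract}
 |\varphi'|_{3/2}\le C(b+|q|)+C\eps|\varphi|_{3/2}.
\end{equation}
Finitely many iterations then prove the lemma.

\emph{Step 1: expansion of the difference.} Fix $S$. For $v\notin S\cup S'$, put $\Delta^{S'}(v)=q^{S\cup S'}(v)-q^{S'}(v)$. Subtracting two instances of~\eqref{eq:lin} gives
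\[
 \Delta^{S'}(v)=E^{S'}(v)+\sum_{\lambda^-=v}K^{S\cup S'}(\lambda)\,\Delta^{S'\cup[\lambda]}(\lambda^+),
\]
where
\[
 E^{S'}(v)=\sigma^{S\cup S'}(v)-\sigma^{S'}(v)+\sum_{\lambda^-=v}\big(K^{S\cup S'}(\lambda)-K^{S'}(\lambda)\big)\,q^{S'\cup[\lambda]}(\lambda^+).
\]
Iterating from $S'=\emptyset$, we get
\[
 q^S(x)-q=\sum_{\omega\text{ from }x}K^S(\omega)E^{[\omega]}(\omega^+).
\]
The response that remains inside $E$ no longer involves $S$. This is what allows the estimate to close.

For $v\in A$, Proposition~\ref{prop:rep}(a) and the chain rule give
\begin{equation}\label{eq:forget}
 \rho^{S'}(A)\le\frac{\rho^{S'}(v)}r\,\rho(A).
\end{equation}
Put $\tilde K(\omega)=K(\omega)\rho^{[\omega]}(\omega^+)/r$. By~\eqref{eq:chain},
\begin{equation}\label{eq:Ktilde}
 \sum_{\omega:x\to v}\tilde K(\omega)=u(v-x).
\end{equation}
A loop with $m+1$ vertices supports $m$ links, and $0\le\partial w(\ell)\le\kappa\,m\,w(\ell)$, where $\kappa=0$ for $\partial_h$ and $\kappa=2$ for $\beta\partial_\beta$. Bound the differences in $E$ by Proposition~\ref{prop:rep}(b) and~\eqref{eq:forget}, the remaining response by~\eqref{eq:resp}, and $K^S(\omega)$ by $K(\omega)$. This shows that $|q^S(x)-q|$ is at most the sum over $y\in S$ of
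\begin{equation}\label{eq:master}
 \sum_{\omega\text{ from }x}\tilde K(\omega)\bigg[b\,u(y-\omega^+)+\sum_{\lambda^-=\omega^+}K(\lambda)\sum_{v\in\lambda}u(y-v)\Big(\kappa+|q|+\sum_{y'\in[\omega]\cup[\lambda]}\varphi(y'-\lambda^+)\Big)\bigg].
\end{equation}
We split~\eqref{eq:master} into three parts, and bound each by $(u*\nu_i*u)(y-x)$ with $\nu_i\ge0$.

\emph{Step 2: the terms without $\varphi$.} Cutting the loop at $\lambda^-$, $\lambda^+$ and one further marked vertex gives
\begin{equation}\label{eq:mass}
 \sum_{\lambda^-=0}K_2(\lambda)|\lambda|\le2H^{*2}(0)+2H^{*3}(0)\le Cz^2\eps^2 .
\end{equation}
With~\eqref{eq:K12}, this shows that $\Sigma:=\sum_{\lambda^-=0}K(\lambda)|\lambda|\le Cz$. By~\eqref{eq:Ktilde}, the terms without $\varphi$ have the required form, with
\[
 \|\nu_1\|_1=b+(\kappa+|q|)\Sigma\le C(b+|q|).
\]

\emph{Step 3: the terms with $y'\in[\lambda]$.} Again by~\eqref{eq:Ktilde}, these have the required form, with
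\[
 \|\nu_2\|_1=\sum_{\lambda^-=0}K(\lambda)\sum_{v\in\lambda}\ \sum_{y'\in[\lambda]}\varphi(y'-\lambda^+).
\]
The part $K_1$ contributes at most $2z\|D*\varphi\|_\infty\le C\eps|\varphi|_{3/2}$. For $K_2$, cut the loop into the arcs $\lambda^-\to y'$, $y'\to\lambda^+$ and $\lambda^+\to\lambda^-$. Only the first can be empty. The vertex $v$ is a non-initial vertex of one of the three, and that arc is bounded by $H*\bar H$. With $t=\lambda^+-y'$, the contribution is at most
\[
 \sum_t\varphi(-t)\Big[(H*\bar H)(t)^2+2H(t)\,(H*\bar H*\bar H)(t)\Big].
\]
By~\eqref{eq:norms} and Lemma~\ref{lem:lines}, this is at most
\[
 \|\varphi\|_3\|H*\bar H\|_3^2+2\|\varphi*H\|_\infty\|H*\bar H*\bar H\|_\infty\le C\eps^2|\varphi|_{3/2}.
\]

\emph{Step 4: the terms with $y'\in[\omega]$.} Write $\omega=(\omega_1,\lambda',\omega_2)$ with $y'\in[\lambda']$. By~\eqref{eq:forget} and Proposition~\ref{prop:rep}(a),
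\[
 \tilde K(\omega)\le\tilde K(\omega_1)K(\lambda')\tilde K(\omega_2).
\]
Sum over $\omega_1$ and $\omega_2$ using~\eqref{eq:Ktilde}. This gives the required form, and after translating $\lambda$ to the origin,
\[
 \|\nu_3\|_1=\sum_{\lambda'^-=0}K(\lambda')\sum_{y'\in[\lambda']}\ \sum_{\lambda^-=0}K(\lambda)|\lambda|\,(u*\varphi)(y'-\lambda'^+-\lambda^+).
\]
In the part $K_1(\lambda')$ we have $y'=0$, so it contributes at most $z\Sigma\|D*\bar u*\varphi\|_\infty$. By~\eqref{eq:mass}, the part $K_2(\lambda')$ contributes at most $C\eps^2\Sigma\|\bar u*\varphi\|_\infty$. Since $|D*\bar u|_3\le|D|_3+|\bar u-\one_0|_3\le C\eps$, both are at most $C\eps|\varphi|_{3/2}$.

The function $\varphi'=\bar u*(\nu_1+\nu_2+\nu_3)*\bar u$ therefore satisfies~\eqref{eq:resp}, and~\eqref{eq:contract} follows from~\eqref{eq:norms}.
\end{proof}

\subsection{Boundary and bulk variations}
We now vary the boundary weight $h$ and the bulk weight $\beta$. The convenient variables are
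\[
 X=\frac h{M_L},\qquad Y=\frac{M_L}{1-M_L}=\frac1r-1,\qquad\text{so that}\quad X=h+\frac hY .
\]

\begin{prop}\label{prop:var}
In the setting of Section~\ref{sec:ir}, we have $\partial_hY>0$, $\partial_\beta Y>0$, and
\begin{equation}\label{eq:var}
 \partial_hX=(1+O(\eps))\,\partial_hY,\qquad\partial_\beta(Y-X)=1+O(\eps).
\end{equation}
Moreover, $M_L$ satisfies~\eqref{eq:burgers}.
\end{prop}

\begin{proof}
Let $\Xi=\hat\tau(0)$, which equals $1/X$ by~\eqref{eq:ward}. For a function $f$ of a path $\gamma$ from the origin, write $\langle f\rangle=\sum_\gamma W^\gamma\rho(\gamma)f(\gamma)$. Thus $\langle1\rangle=\Xi$. With $m$ the number of steps, \eqref{eq:path} and the chain rule give
\begin{equation}\label{eq:dXi}
 \partial\Xi=\frac{\partial\beta}\beta\langle m\rangle-q\langle m+1\rangle-\Big\langle\sum_{j=0}^m\big(q^{\gamma[0,j)}(\gamma_j)-q\big)\Big\rangle .
\end{equation}
By~\eqref{eq:ir},
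\[
 \|\bar H\|_1=1+\beta\Xi=(\mu+z)\,\Xi/r=(1+O(\eps))\,\Xi/r .
\]

To estimate $\langle m\rangle$, cut $\gamma$ at a marked step, translate that step to $(0,v)$, and reverse the first piece. This gives
\[
 \langle m\rangle=\beta\sum_vD(v)\sum_{\gamma\text{ from }0}\ \sum_{\gamma'\text{ from }v}W^\gamma W^{\gamma'}\rho(\gamma)\rho^\gamma(\gamma').
\]
Replacing $\rho^\gamma(\gamma')$ by $\rho(\gamma')$ yields $\beta\Xi^2$. Cutting a path at $y$ shows that $\langle\one_{y\in\gamma}\rangle\le\tau(y)\|\bar H\|_1\le2\Xi G(y)$. So by Proposition~\ref{prop:rep}(b), the error in the replacement is at most
\[
 4\beta\Xi^2\,(G*D*G*u)(0)\le4\beta\Xi^2|G|_3|D*G|_3|\bar u|_3\le C\eps\beta\Xi^2 .
\]
Hence
\[
 \langle m\rangle=(1+O(\eps))\beta\Xi^2,\qquad\langle m+1\rangle=(1+O(\eps))\,\Xi^2/r .
\]

By Lemma~\ref{lem:response}, the last term of~\eqref{eq:dXi} is at most $\langle\sum_{i<j}\varphi(\gamma_i-\gamma_j)\rangle$ in absolute value. Cutting $\gamma$ at times $i$ and $j$ bounds this by
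\[
 \Xi\,\|H*\varphi\|_\infty\|\bar H\|_1\le C\eps(b+|q|)\,\Xi^2/r .
\]
Divide~\eqref{eq:dXi} by $-\Xi^2$. Since $q/r=\partial Y$, we obtain
\begin{equation}\label{eq:dX}
 \partial X=(1+O(\eps))\,\partial Y-(1+O(\eps))\,\partial\beta+O(\eps)\,b/r .
\end{equation}

\emph{Boundary variation.} For $\partial=\partial_h$ we have $b/r=1$ and $\partial_hY=\sum_yu(y)\ge1$. The last term of~\eqref{eq:dX} is absorbed by the first, which gives the first equation in~\eqref{eq:var}. Since $\partial_hX=1/M_L-(h/Y^2)\partial_hY$, it can also be written as
\begin{equation}\label{eq:dhY}
 \big(1+h/Y^2\big)\partial_hY=(1+O(\eps))/M_L .
\end{equation}

\emph{Bulk variation.} For $\partial=\beta\partial_\beta$ we have $b/r=\partial\beta=\beta$. The last term of~\eqref{eq:dX} is absorbed by the second. Since $\partial_\beta X=-(h/Y^2)\partial_\beta Y$, we get
\begin{equation}\label{eq:dbY}
 \partial_\beta(Y-X)=\big(1+h/Y^2\big)\partial_\beta Y=1+O(\eps).
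\end{equation}
In particular $\partial_\beta Y>0$. Dividing~\eqref{eq:dbY} by~\eqref{eq:dhY} gives~\eqref{eq:burgers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Integrate~\eqref{eq:var} and let $L\to\infty$, using Lemma~\ref{lem:limit}. The constants do not depend on $\beta_0$ or $h_0$. With $X$ and $Y$ now formed from $M$, we find that $M$ is non-decreasing in $\beta$ and that, for all $0\le\beta'\le\beta$ and $0<h'\le h$,
\begin{align}
 (Y-X)(\beta,h)-(Y-X)(\beta',h)&=(1+O(\eps))(\beta-\beta'),\label{eq:int1}\\
 X(\beta,h)-X(\beta,h')&=(1+O(\eps))\big(Y(\beta,h)-Y(\beta,h')\big).\label{eq:int2}
\end{align}
At fixed $h$, the quantity $Y-X$ is a function of $M$. So~\eqref{eq:int1} shows that the monotonicity is strict, which proves (i).

As $h\downarrow0$, we have $X\to1/\chi$ by Lemma~\ref{lem:limit}. Also $Y\to\theta/(1-\theta)$, which is finite by~\eqref{eq:apriori}. Put
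\[
 f(\beta)=\frac{\theta(\beta)}{1-\theta(\beta)}-\frac1{\chi(\beta)} .
\]
Then $f(0)=-1$, and $f(\beta)-f(\beta')=(1+O(\eps))(\beta-\beta')$ by~\eqref{eq:int1}. So $f$ is continuous and has a unique zero $\beta_c=1+O(\eps)$. If $\theta>0$, then $\chi=\lim_{h\downarrow0}M/h=\infty$. Thus at most one of the two terms of $f$ is non-zero, and they are its positive and negative parts. This proves (ii).

Letting $h'\downarrow0$ in~\eqref{eq:int2} gives
\[
 X=\frac1\chi+(1+O(\eps))\Big(Y-\frac\theta{1-\theta}\Big).
\]
Together with (ii), this is the equation of state. At $\beta_c$ it reads $h=(1+O(\eps))M^2/(1-M)$, which completes (iii).

For $h>0$, (iv) follows from~\eqref{eq:ir} and the $\ell^1$ convergence in Lemma~\ref{lem:limit}. Since $(1-\hat D)^{-1}\in L^3$, the functions $\tau_{\beta,h}$ remain bounded in $\ell^2$ as $h\downarrow0$. They increase to $\tau_\beta$, so they converge in $\ell^2$. Their Fourier transforms then converge almost everywhere along a subsequence, which gives the statement for $\hat\tau_\beta$.
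\end{proof}

The theorem has the following consequence for random forests on the torus in zero field.

\begin{coro}[Sharpness in zero field]\label{cor:torus}
Assume $\eps(D)\le\eps_0$. If $\beta<\beta_c$, there is $c=c(\beta,D)>0$ such that, for all large $L$ and all $x$,
\[
 \PP^L_{\beta,0}[0\lr x]\le2e^{-c|x|_\infty},
\]
where $|x|_\infty$ is measured on the torus. If $\beta\le\beta_c$, the largest tree under $\PP^L_{\beta,0}$ has $o(L^d)$ vertices in probability.
\end{coro}

\begin{proof}
Let $\beta<\beta_c$, and let $\Lambda_n$ be the boxes of Appendix~\ref{app:limit}. Since $\chi<\infty$, we can fix $n$ with $\beta\sum_{y\notin\Lambda_{n-1}}\tau_\beta(y)\le1/4$. On the torus with field $h$, put
\[
 \psi_L(h)=\sum_{\gamma\subset\Lambda_n\text{ from }0}W^\gamma\rho(\gamma)\sum_{y\notin\Lambda_n}W_{\gamma_my}.
\]
For $h>0$ we have $\limsup_L\psi_L(h)\le1/4$. Integrating $q^S_y\le q_y^\emptyset$ shows that lowering the field from $h$ to $0$ multiplies each $\rho^S(x)$ by at most $1/r$. Hence $\psi_L(0)\le r^{-|\Lambda_n|}\psi_L(h)$. As $\theta=0$, we may choose $h$ so small that $\psi_L(0)\le1/2$ for all large $L$. Cutting a path at its first exit from $\Lambda_n$ now gives, in zero field,
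\[
 \tau(x)\le\tfrac12\max_{y\in\Lambda_{n+1}}\tau(x-y)\qquad\text{for }x\notin\Lambda_n .
\]
Iteration proves the first claim.

For the second, take $h=L^{-d}$. Since $\partial_h\log Z=L^d(1-M_L)$ and $M_L$ is non-decreasing in $h$,
\[
 \mathbb E^L_{\beta,0}\prod_{T\subset\T}(1+h|T|)e^{-h|T|}=e^{-1}\frac{Z(h)}{Z(0)}\ge e^{-M_L(\beta,L^{-d})}.
\]
The right side tends to $1$ when $\theta(\beta)=0$. Each factor on the left is at most $1$ and is strictly decreasing in $h|T|$. So $\max_Th|T|\to0$ in probability.
\end{proof}

\appendix
\section{The infinite-volume limit}\label{app:limit}
No assumption on $\eps$ is needed here. Let $R=\max\{|x|_\infty:D(x)>0\}$ and $\Lambda_n=\{|x|_\infty\le nR\}$. The \emph{wired} model on $\Lambda_n$ identifies the complement of $\Lambda_n$ with $\delta$, so that $h_x=h+\sum_{y\notin\Lambda_n}W_{xy}$. Denote its functions $\rho$ and $\tau$ by $\rho_n$ and $\tau_n$. We regard functions on $\T$ as functions on a fundamental domain centred at the origin.

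\begin{lemm}\label{lem:limit}
For $h>0$, the limit $M$ exists and equals $1-\lim_n\rho_n(0)$. The torus two-point functions converge in $\ell^1$ to $\tau_{\beta,h}$, and $h\sum_x\tau_{\beta,h}(x)=M$. As $h\downarrow0$, $M$ decreases and $\tau_{\beta,h}$ increases. Finally, $\theta=1-\lim_n\rho_n(0)|_{h=0}$.
\end{lemm}

\begin{proof}
Wiring does not change $a_x$. So by~\eqref{eq:cycles}, $\rho_n(A)=\rho^{\T\setminus\Lambda_n}(A)$ for $A\subset\Lambda_n$ and large $L$. By Proposition~\ref{prop:rep}(a) and~\eqref{eq:path}, $\rho_n(0)$ and $\tau_n(0,x)$ increase to limits $r_\infty$ and $\tau_\infty(x)$. On the torus, for the same reason, $\liminf_Lr\ge r_\infty$ and $\liminf_L\tau(x)\ge\tau_\infty(x)$.

The shell $S_n=\Lambda_{n+1}\setminus\Lambda_n$ separates $\Lambda_n$ from the rest of the torus. Hence~\eqref{eq:cycles} factorizes and $\rho^{S_n}(0)=\rho_n(0)$. For fixed $N$ and large $L$, Proposition~\ref{prop:rep}(b), \eqref{eq:uG} and~\eqref{eq:apriori} give
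\[
 N(r-r_\infty)\le\sum_{n=0}^{N-1}\big(r-\rho^{S_n}(0)\big)\le r\hat u(0)\le\frac{h+\beta}h .
\]
Thus $r\to r_\infty$.

Identity~\eqref{eq:ward} in the wired box shows that $\sum_x\tau_\infty(x)\le1/h$, and that
\[
 0\le1-\rho_n(0)-h\sum_x\tau_n(0,x)\le\beta\sum_{x\notin\Lambda_{n-1}}\tau_\infty(x)\longrightarrow0 .
\]
Therefore $h\sum_x\tau_\infty(x)=1-r_\infty=\lim_Lh\sum_x\tau(x)$. Together with $\liminf_L\tau(x)\ge\tau_\infty(x)$, this gives convergence in $\ell^1$.

Monotonicity in $h$ follows from Proposition~\ref{prop:rep}(a). The last assertion follows by exchanging the suprema of $\rho_n(0)$ over $n$ and over $h>0$.
\end{proof}

\section{Bounds on the lace diagrams}\label{app:diagrams}
We prove~\eqref{eq:Pi} under the hypothesis~\eqref{eq:boot}. A lace with $N$ edges cuts the walk into $2N-1$ pieces. Call their displacements $x_1,y_1,x_2,\dots,y_{N-1},x_N$, in order, and put $y_0=y_N=0$. Only the pieces $x_2,\dots,x_{N-1}$ can be empty. The $i$-th edge of the lace spans the displacement $y_{i-1}+x_i+y_i$.

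Keep only the factors $1-U_{st}$ with $p<s<t\le p'$ for some piece $[p,p']$. Each piece then carries the weight of an arc. By~\eqref{eq:U},
\[
 \Pi^{(N)}(x)\le\sum_{\sum x_i+\sum y_i=x}\ \prod_{i=1}^NP_i(x_i)\,\bar u(y_{i-1}+x_i+y_i)\prod_{i=1}^{N-1}H(y_i),
\]
where $P_1=P_N=H$, and $P_i=\bar H$ otherwise. Put $B_i=P_i*\bar u$. Summing over the $x_i$ gives
\begin{equation}\label{eq:ladder}
 \sum_x\Pi^{(N)}(x)\le\sum_{y_1,\dots,y_{N-1}}\prod_{i=1}^NB_i(y_{i-1}+y_i)\prod_{i=1}^{N-1}H(y_i).
\end{equation}
By~\eqref{eq:norms} and Lemma~\ref{lem:lines}, we have $|B_i|_{3/2}\le C$ and $|B_1|_{3/2}+\|B_N\|_\infty\le C\eps$. We also have
\begin{equation}\label{eq:step}
 \sup_{y'}\sum_yB_i(y'+y)H(y)\le|B_i|_{3/2}|H|_3\le C\eps .
\end{equation}
Bound $B_N$ by its supremum, and sum over $y_{N-1},\dots,y_1$ in turn. This shows that~\eqref{eq:ladder} is at most $(C\eps)^N$, which gives the first bound in~\eqref{eq:Pi}.

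For the second bound, use~\eqref{eq:cos} to move the factor $1-\cos k\cdot x$ onto a single piece. This produces $2N-1$ terms, each with a factor $2N-1$.

Suppose first that the weighted piece is $x_i$. Since $\bar H_k=H_k$, the function $B_i$ is replaced by $H_k*\bar u$, which is at most $|H'_k|_{3/2}|\bar u|_3\le C(1-\hat D(k))$. Sum over $y_{i-1},\dots,y_1$ and over $y_i,\dots,y_{N-1}$ using~\eqref{eq:step}. This gives a factor $(C\eps)^{N-1}$. When $N=1$, we use $H_k(0)=0$ instead:
\[
 \sum_xH_k(x)\bar u(x)\le|H'_k|_{3/2}|\bar u-\one_0|_3\le C\eps(1-\hat D(k)).
\]

Suppose next that the weighted piece is $y_i$. Sum over $y_i$ first. By H\"older's inequality in $\ell^3$ and the last bound in~\eqref{eq:norms},
\[
 \sum_{y_i}B_i(y_{i-1}+y_i)H_k(y_i)B_{i+1}(y_i+y_{i+1})\le|B_i|_{3/2}|H'_k|_{3/2}|B_{i+1}|_{3/2}\le C(1-\hat D(k)).
\]
The remaining sums give $(C\eps)^{N-2}$ by~\eqref{eq:step}. When $N=2$, the factor $|B_1|_{3/2}$ supplies a factor $C\eps$.

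Altogether,
\[
 \sum_x(1-\cos k\cdot x)\Pi^{(N)}(x)\le CN^2(C\eps)^{\max(1,N-2)}(1-\hat D(k)).
\]
Summing over $N$ completes the proof of~\eqref{eq:Pi}.

\end{document}
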